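\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[margin=1.1in]{geometry}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Conjecture}[Theorem]{Conjecture}
\newtheorem{Question}[Theorem]{Question}
\theoremstyle{definition}
\newtheorem{Setup}[Theorem]{Set-up}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}
\newcommand{\NN}{\mathbb N}
\newcommand{\PP}{\mathbb P}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\LL}{\mathcal L}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title[Symbolic powers of very general points in $\PP^N$]
{The Hilbert function of the symbolic powers of many very general points in $\PP^N$}
\author{Claude}
\date{Autonomous unpublished manuscript}

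\begin{abstract}
We prove that for every $N$ there is an integer $r_0$ such that $r\geq r_0$ general points of $\PP^N_{\CC}$, taken with any common multiplicity $m$, impose conditions of maximal rank on the forms of every degree. The threshold $r_0$ does not depend on $m$. This determines the Hilbert function, and in particular the initial degree, of every symbolic power of the ideal of $r\geq r_0$ very general points. The maximal rank statement holds on every smooth polarized complex projective variety.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the classical problem of interpolation with multiplicities.

\begin{Question}\label{question}
Let $X$ be a set of $r$ very general points of $\PP^N=\PP^N_{\CC}$. How many independent conditions does vanishing to order $m$ on $X$ impose on forms of degree $d$? In particular, what is the least degree $\alpha_m(X)$ of a nonzero form satisfying them?
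\end{Question}

The forms in question make up the symbolic power $I_X^{(m)}$ of the ideal of $X$ in $R=\CC[x_0,\ldots,x_N]$. Each point imposes $\binom{m+N-1}{N}$ linear conditions, which gives an upper bound for $\alpha_m(X)$. Lower bounds are much harder to obtain. They were needed by Nagata for Hilbert's fourteenth problem \cite{Na}, and by Chudnovsky for the Schwarz lemma in several variables \cite{Ch}.

Chudnovsky conjectured that $\alpha_m(X)/m\geq(\alpha_1(X)+N-1)/N$. Fouli, Mantero and Xie proved this for very general points \cite{FMX}, and H\`a and Sivakumar recently proved it for all finite sets \cite{HS}. The growth rate of $\alpha_m(X)$ is now known as well. OpenAI proved Nagata's conjecture \cite{O1} and showed that the Seshadri constant of sufficiently many very general points is maximal in every dimension \cite{O2,O3}; see also \cite{Br,It,LU}. Thus $\alpha_m(X)/m$ tends to $r^{1/N}$ when $r$ is large.

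These results do not give the value of $\alpha_m(X)$. The conjectures of Segre, Harbourne, Gimigliano and Hirschowitz for $N=2$ (see \cite{Ci}), and of Iarrobino for arbitrary $N$ \cite{Ia}, predict that for many points the count of conditions is exactly right. In qualitative form the prediction is the following.

\begin{Conjecture}\label{conj}
For every $N$ there is an integer $r_0$ such that, if $X$ consists of $r\geq r_0$ very general points of $\PP^N$, then for all $m\geq1$ and $d\geq 0$
\begin{equation}\label{HF}
\dim\big(R/I_X^{(m)}\big)_d=\min\left\{\binom{d+N}{N},\ r\binom{m+N-1}{N}\right\}.
\end{equation}
\end{Conjecture}

Earlier work establishes \eqref{HF} in the following cases, among others:
\begin{itemize}
\item $m=2$, with a known list of exceptions \cite{AH1};
\item $N=3$, $m\leq5$ and $d\geq 11$ \cite{BBCS};
\item $r$ larger than a bound depending on both $N$ and $m$ \cite{AH2};
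\item $N=2$, when $r\geq 16$ is a square \cite{Ev} or $r\geq4m^2$ \cite{Ro}.
\end{itemize}

In this paper we obtain:
\begin{itemize}
\item a proof of Conjecture~\ref{conj} in every dimension, and of its analogue on every smooth polarized complex projective variety (Theorem~\ref{main});
\item the exact initial degree and regularity of $I_X^{(m)}$ for all $m$, when $r\geq r_0$ (Corollary~\ref{alpha});
\item the Hilbert function of the ideal generated by the $e$-th powers of $r\geq r_0$ general linear forms, for all $e$ (Corollary~\ref{powers}).
\end{itemize}
Our main concern is the case $N\geq3$; the plane serves as the base of an induction. We do not compute $r_0$, and the value that the proof would give is far larger than the predicted one, which is about $2^N$.

The proof works with spaces of monomials. Asymptotic arguments may neglect the monomials near the boundary of a polytope, whereas \eqref{HF} requires us to account for each of them. We therefore prove a stronger statement: \emph{every} set of lattice points which is close to a large simplex, and has the right cardinality, solves the interpolation problem (Theorem~\ref{poised}). Section~2 collects the operations on monomial spaces. In Section~3 we pass from a simplex to a slab of exactly prescribed height, to whose layers the induction hypothesis applies. The layers then have slightly different sizes, and in Section~4 we make them equal.

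Several tools come from earlier work. Cutting sets of exponents by hyperplanes is Dumnicki's method \cite{Du}. The use of compressions and of a nodal cubic to change the shape of a simplex is due to OpenAI \cite{O1,O2,O3}, and Lemma~\ref{thin} is a version of that construction with error terms. The limit taken in Proposition~\ref{rough} is in the spirit of the differential Horace method \cite{AH2,Ev}. Step~2 in the proof of Theorem~\ref{poised} was suggested by sorting algorithms such as the one in \cite{Le}.

\section{Interpolation by monomials}

We first fix notation and list the degenerations that we use.

\begin{Setup}\label{setup}
Write $[q]=\{0,\ldots,q-1\}$ and $t_+=\max\{t,0\}$, and put
$$\Delta_n(m)=\{a\in\NN^n : a_1+\cdots+a_n<m\},\qquad c_n(m)=|\Delta_n(m)|=\binom{m+n-1}{n}.$$
Let $W$ be a finite-dimensional space of holomorphic functions on a connected manifold of dimension $n$. We denote by $\rk_r(W)$ the largest rank of the map $W\to\bigoplus_{i=1}^r\mathcal O_{p_i}/\mathfrak m_{p_i}^m$; it is attained at general points $p_i$. We call $W$ \emph{$m$-poised} if $\dim W=rc_n(m)=\rk_r(W)$ for some $r$. For a finite set $A\subset\ZZ^n$, let $V_A$ be the span of the monomials $x^a$, $a\in A$. We apply to $A$ all terms defined for $V_A$.

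We say that $W$ \emph{degenerates} to $W'$ if, after local changes of coordinates, suitable bases of $W$ converge to a basis of $W'$, or if $W'$ is reached by finitely many such limits. Then $\rk_r(W)\geq\rk_r(W')$ by semicontinuity. There are three basic examples.
\begin{enumerate}
\item[(D1)] We may apply an affine automorphism of $\ZZ^n$ to $A$.
\item[(D2)] Order the exponents by a linear form $\omega$. Ties are always broken by a small generic perturbation of $\omega$. The substitution $x\mapsto\tau^\omega x$, $\tau\to0$, degenerates a space of Laurent polynomials to the span of its \emph{initial}, that is least, monomials. If $\omega$ has positive coefficients, the same holds for convergent power series.
\item[(D3)] The \emph{compression} of $A$ along $e_i$ replaces the $l$ points of $A$ on each line parallel to $e_i$ by the points of that line with $a_i\in[l]$. It results from $x_i=1+\tau\xi$, $\tau\to0$, because $l$ distinct powers of $x_i$ span a space with vanishing orders $0,\ldots,l-1$ at $1$. By (D1), we may compress along any primitive vector.
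\end{enumerate}
Compressing along $e_1,\ldots,e_n$ in turn produces a \emph{staircase}, that is, a subset of $\NN^n$ closed under decreasing coordinates.
\end{Setup}

\begin{Lemma}\label{cut}
Let $W$ be a finite-dimensional space of Laurent polynomials, $T\subset\ZZ^n$ a finite set, and $\omega$ a linear form. Assume that every exponent outside $T$ that occurs in $W$ has larger weight than every element of $T$, and that the truncation map $W\to V_T$ is surjective, with kernel $W'$. Then
$$\rk_{r+r'}(W)\geq\rk_r(T)+\rk_{r'}(W').$$
In particular, if a hyperplane cuts $A$ into two $m$-poised sets, then $A$ is $m$-poised.
\end{Lemma}

\begin{proof}
By Gaussian elimination there are $\rk_r(T)$ distinct elements $a_i\in T$ and functionals $\phi_i$, which are combinations of derivatives of order less than $m$ at $r$ points of the torus, such that $\phi_i(x^{a_i})=1$ and $\phi_i(x^a)=0$ for all $a\in T$ preceding $a_i$. As $\tau\to0$, the functional $F\mapsto\tau^{-\omega(a_i)}\phi_i(F(\tau^\omega x))$ on $W$ tends to the coefficient of $x^{a_i}$. These coefficients are independent on $W$ and vanish on $W'$. Together with the conditions at $r'$ general points they therefore have rank at least $\rk_r(T)+\rk_{r'}(W')$.
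\end{proof}

\begin{Lemma}\label{examples}
The following sets are $m$-poised.
\begin{enumerate}[$($a$)$]
\item Every product $\Delta_{n_1}(m)\times\Delta_{n_2}(m+n_1)\times\Delta_{n_3}(m+n_1+n_2)\times\cdots$.
\item The set $T_s=\{a\in\NN^n : a_1<s(m-a_2-\cdots-a_n)\}$, for every integer $s\geq1$.
\item For every $k\geq1$, a set $G_k\subset\NN^n$ with $k^nc_n(m)$ elements such that
$$\{a\in\NN^n:\nu(a)\leq k-C/m\}\subseteq G_k\subseteq\{a\in\NN^n:\nu(a)\leq k+C/m\},$$
where $\nu(a)=\sum_i a_i/(m+i-1)$ and $C$ depends only on $n$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(a): It suffices to cut $\Delta_i(m)\times\Delta_j(m+i)$ by hyperplanes into unimodular copies of $\Delta_{i+j}(m)$. Taking partial sums, write its elements as pairs of chains $0\leq u_1\leq\cdots\leq u_i<m$ and $0\leq v_1\leq\cdots\leq v_j<m+i$. Cut along the hyperplanes $v_b=u_a+a-\frac12$. On each piece the numbers $p_b=\#\{a:u_a+a\leq v_b\}$ are constant. Inserting $v_b-p_b$ between $u_{p_b}$ and $u_{p_b+1}$ maps the piece bijectively onto the set of weakly increasing chains of length $i+j$ in $[m]$.

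(b): The pieces $i\mu\leq a_1<(i+1)\mu$, where $i\in[s]$ and $\mu=m-a_2-\cdots-a_n$, are unimodular copies of $\Delta_n(m)$.

(c): To $a\in\NN^n$ we attach integers $\gamma_i,\rho_i,\mu_i$, starting from $\rho_0=0$ and $\mu_0=m$. If $\rho_{i-1}+a_i<\mu_{i-1}$, put $\gamma_i=0$, $\rho_i=\rho_{i-1}+a_i$ and $\mu_i=\mu_{i-1}$. Otherwise put $\mu_i=m+i-1$ and write
$$\rho_{i-1}+a_i-\mu_{i-1}=(\gamma_i-1)\mu_i+\rho_i,\qquad 0\leq\rho_i<\mu_i.$$
Let $G_k=\{a:\sum\gamma_i<k\}$. In both cases $a_i/(m+i-1)=\gamma_i+\rho_i/\mu_i-\rho_{i-1}/\mu_{i-1}+O(1/m)$, and summing over $i$ gives the two inclusions.

The values of $\gamma_1,\gamma_2,\ldots$ are separated by successive hyperplane cuts. Fix $\gamma$, and let $n_1,n_2,\ldots$ be the lengths of the constant runs in its sequence of partial sums. The coordinates $\rho_i$ identify the corresponding piece with the product in (a), which has $\binom{n}{n_1,n_2,\ldots}c_n(m)$ elements. The partial sums range over all weakly increasing sequences in $[k]$, so these multinomial coefficients add up to $k^n$.
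\end{proof}

Fix an order as in (D2), a multiplicity $\mu$ and $\rho$ general points. The \emph{residual} $A'\subseteq A$ is the set of initial exponents of the elements of $V_A$ that vanish to order $\mu$ at these points. When the $\rho c_n(\mu)$ conditions are independent on $V_A$, we say that $A'$ is obtained by \emph{imposing $\rho$ points}. For a final segment $F$ of $A$ we have, with ranks taken for the multiplicity $\mu$,
\begin{equation}\label{segment}
|A'\cap F|=|F|-\rk_\rho(F).
\end{equation}
Hence $A'\subseteq A\setminus F$ if $\rk_\rho(F)=|F|$. If $\rk_\rho(F)=\rho c_n(\mu)$, then the conditions are independent on $V_A$ and $A'\supseteq A\setminus F$. In particular, if the last $\rho c_n(\mu)$ elements of $A$ form a $\mu$-poised set, then imposing $\rho$ points simply deletes them.

The next lemma allows induction on the dimension.

\begin{Lemma}\label{slices}
Let $B\subset\ZZ^{N-n}$ be such that $\Delta_n(\mu)\times B$ is $m$-poised, and let $A=\bigcup_{b\in B}A_b\times\{b\}$ with $A_b\subset\ZZ^n$. Suppose that each $A_b'$ is obtained from $A_b$ by imposing $\rho$ points of multiplicity $\mu$, with the same $\rho$ and the same order for all $b$. If $\bigcup_bA'_b\times\{b\}$ is $m$-poised, then so is $A$.
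\end{Lemma}

\begin{proof}
We may assume $A\subset\NN^N$. Apply Lemma~\ref{cut} once for each of the $\rho$ points, in coordinates centered at that point, with $T=\Delta_n(\mu)\times B$ and with $\omega$ the degree in the first $n$ variables. By (D2), the last kernel degenerates to the set $\bigcup_bA'_b\times\{b\}$.
\end{proof}

\section{From simplices to slabs}

In this section $n\geq2$. Unless stated otherwise, $C$ and the implied constants depend only on $n$. Each construction can be carried out on finitely many sets at once, with the same changes of coordinates. We shall later apply it in this way to the slices of a set of higher dimension.

For $H\in\RR_{>0}^n$, let $S(H)$ be the simplex with vertices $0,H_1e_1,\ldots,H_ne_n$, and put
$$\Sigma(H,\lambda)=\Big\{a\in\NN^n:\sum_i\big(a_i+\tfrac12\big)/H_i<\lambda\Big\}.$$
In the next lemma the inner estimate is much sharper than the outer one, and this will be essential.

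\begin{Lemma}\label{thin}
Let $H_1\geq2H_i$ and let $D\geq2$ be real. Let $H'$ be obtained from $H$ by replacing $(H_1,H_i)$ with $(DH_1,H_i/D)$. If $\Sigma(H,\lambda)\subseteq A\subseteq\Sigma(H,\lambda')$, then $A$ degenerates to a set $A'$ with
$$\Sigma\Big(H',\lambda-\frac C{H_1}-\frac C{DH_i}\Big)\subseteq A'\subseteq\Sigma\Big(H',\lambda'+\frac{C}{H_i'}\Big).$$
\end{Lemma}

\begin{proof}
Only the variables $x=x_1$ and $y=x_i$ will change. Put $s=H_1/H_i$. The plane slices of the two bounding sets have the form
$$\Theta(s,h)=\{(a,j)\in\NN^2:a+\tfrac12<s(h-j-\tfrac12)\},$$
for finitely many $h$. We give one degeneration that takes each $\Theta(s,h)$ to a set between
\begin{equation}\label{between}
\Theta\Big(sD^2,\frac hD-\frac{C(s+D)}{sD^2}\Big)\quad\text{and}\quad\Theta\Big(sD^2,\frac hD+C\Big).
\end{equation}
This suffices. Indeed, a space lying between two others has, along a subsequence, a limit lying between their limits, and (D2) makes the final limit monomial. Put $\alpha=2sD$, $\sigma=4s$ and $g=h/2$, so that $\alpha\geq\sigma$.

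\emph{Step 1.} Let $l_j$ be the length of row $j$ of $\Theta(s,h)$, so $|l_j-s(h-j-\frac12)_+|\leq\frac12$. The functions $u,v=y\mp(x-1)\sqrt x$ are local coordinates at $(1,0)$, and $uv=y^2-x(x-1)^2$. Since $l_j\geq l_{j+2}+3$ whenever $l_{j+2}>0$, we have for every $\tau$
$$V_{\Theta(s,h)}=\bigoplus_{j\geq0}(uv-\tau)^jE_j,\qquad E_j=\CC[x]_{<l_{2j}}\oplus y\,\CC[x]_{<l_{2j+1}}.$$
Substituting $uv=\tau+\tau'w$ and letting $\tau'\to0$ gives $\bigoplus_jw^jE_j|_{uv=\tau}$.

Fix an irrational $\theta\in(0,1/\sigma)$. For $n_j=\dim E_j>0$ put $b=\lceil\theta n_j\rceil$, $a=n_j+1-b$ and $I_j=\{1-b,\ldots,a-1\}$. From $n_j\leq2l_{2j+1}+s+1$ we get $b\leq l_{2j+1}+1\leq l_{2j}$, and hence $a\geq b$. On the curve $uv=\tau$, expand $F\in E_j$ as
$$F=\sum_{e\geq0}F_e(\tau)u^e+\sum_{e<0}F_e(\tau)v^{-e}.$$
The map $F\mapsto(F_e(\tau))_{e\in I_j}$ is bijective for $\tau=0$, and hence for small $\tau$. To see this, let $F=f_0(x)+yf_1(x)$ vanish to order $a$ on $v=0$ and to order $b$ on $u=0$. Then $f_0=(x-1)^bg_0$ and $f_1=(x-1)^{b-1}g_1$. Now $g_0-\sqrt x\,g_1$ is a combination of $n_j-2b+1=a-b$ distinct powers of $x$ that vanishes to order $a-b$ at $1$. So $F=0$.

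Substitute $u=\tau^\theta\xi$ and $v=\tau^{1-\theta}/\xi$. Since $b-1<\theta n_j<b$, the terms with $e\in I_j$ receive smaller powers of $\tau$ than all the others. Thus, as $\tau\to0$, the space $E_j|_{uv=\tau}$ tends to the span of the $\xi^e$, $e\in I_j$. We have reached the set whose row $j$ is $I_j$.

For a nonempty row, $\sigma(g-j-\frac12)-1\leq n_j\leq\sigma(g-j+C)$, and the left end of $I_j$ is $\sigma\theta(j-g)+O(1)$. Choose $\theta$ and an integer $\beta$ with $\beta+\sigma\theta$ sufficiently close to $\alpha$, and shear by $(e,j)\mapsto(e+\beta j,j)$. Measured from a suitable real origin, row $j$ now contains all lattice points of the first interval below and is contained in the second:
$$\big[\alpha j,\ \alpha j+\sigma(g-j-\tfrac12)-C\big),\qquad\big[\alpha j-C,\ \alpha j+\sigma(g-j+C)\big].$$

\emph{Step 2.} Compress vertically and then horizontally. The length of the new row $c$ is the number of columns that had more than $c$ points.

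Put $t=\sigma g-C-\alpha c$ and $\phi(\xi)=\min\{\alpha,\xi_+\}$. Since $\alpha\geq\sigma$, the interval of length $\phi(t-\sigma(j+\frac12))$ starting at $\alpha(j+c)$ lies in each of the rows $j,\ldots,j+c$. These intervals are disjoint, and their union has at most $\alpha/\sigma+2$ components. By the midpoint rule their total length is at least
$$\frac1\sigma\int_{-\infty}^t\phi-C\sigma\ \geq\ \frac\alpha\sigma\Big(t-\frac\alpha2\Big)-C\sigma.$$
So row $c$ has length at least $sD^2(h/D-c-\frac12)-C(s+D)$.

Conversely, a column with more than $c$ points has abscissa between $\alpha(j+c)-C$ and $\alpha j+\sigma(g-j+C)$ for some $j\geq0$. This forces $j\leq j^*=g-\alpha c/\sigma+2C$, so the abscissa lies in $[\alpha c-C,\alpha c+\alpha j^*]$. As $\alpha j^*=sD^2(h/D-c)+2C\alpha$, we obtain \eqref{between}.
\end{proof}

\begin{Setup}\label{models}
Fix $m$. Let $P\subset\RR^n$ be a convex polytope of dimension $n$. Its \emph{weight} is $w(P)=\vol(P)/c_n(m)$. We measure distances in the norm with unit ball $P-P$. A set $A\subset\ZZ^n$ is an \emph{$\epsilon$-model} of $P$ if
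\begin{itemize}
\item $\ZZ^n$ contains $n$ linearly independent vectors of norm at most $\epsilon/m$, and
\item $A$ and $P\cap\ZZ^n$ differ only in points within distance $\epsilon/m$ of $\partial P$.
\end{itemize}
We use the same definition for $n=1$, and we always take $\epsilon$ small in terms of $n$. By John's theorem, in suitable affine coordinates $P$ lies between the balls of radii $1$ and $n$ about the origin. So $A$ lies between the sets of lattice points of two homothets of $P$ with ratios $1\pm C\epsilon/m$. Also, $\ZZ^n$ has a fundamental domain of diameter $O(\epsilon/m)$. This gives the following properties.
\begin{enumerate}
\item[(M1)] $|A|=(1+O(\epsilon/m))\vol(P)$, and $w(P)\geq1/(C\epsilon^n)$.
\item[(M2)] A hyperplane cuts $A$ into $O(\epsilon)$-models of the two pieces of $P$, even if it is first moved by $O(\epsilon/m)$. Here the constant also depends on a lower bound for the relative volumes of the pieces.
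\item[(M3)] The compression of $A$ along a primitive vector of norm $O(\epsilon/m)$ is an $O(\epsilon)$-model of the compression of $P$. The latter is defined by sliding each chord until it starts on the coordinate hyperplane.
\end{enumerate}
For (M3), note that compression commutes with homotheties up to translation, and that a chord of lattice length $l$ on a lattice line contains $l+O(1)$ lattice points.

The hyperplanes $a_i+a_{i+1}+\cdots+a_j\in\ZZ$ cut $\RR^n$ into simplices of volume $1/n!$, called \emph{alcoves}. A polytope $\Pi$ is \emph{alcoved} if it is a union of alcoves, and $\#\Pi$ denotes their number. We say that $P$ has \emph{type} $\Pi$ if it is a real affine image of $\Pi$. A product of simplices has a type with $\#\Pi$ dividing $n!$.
\end{Setup}

\begin{Lemma}\label{corner}
Let $P$ be a simplex that has an $\epsilon$-model. There is $H$ with $\vol S(H)=\vol P$ and $H_1/2\geq H_i\geq m/(C\epsilon)$ for $i\geq2$, such that every $\epsilon$-model of $P$ degenerates to a set between $\Sigma(H,1-C\epsilon/m)$ and $\Sigma(H,1+C\epsilon/m)$.
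\end{Lemma}

\begin{proof}
Some primitive vector of norm $O(\epsilon/m)$ points from a vertex of $P$ into the interior. Take it as $e_n$ and compress along it. The result is a simplex with a facet in $a_n=0$, and its slices parallel to this facet are homothetic. By induction on $n$, operations of the same kind on the first $n-1$ coordinates turn it into some $S(H)$. By (M3) our model has become an $O(\epsilon)$-model of $S(H)$. In particular $H_i\geq m/(C\epsilon)$ for all $i$.

Arrange that $H_1\geq H_2\geq\cdots$. Compress along $e_1+e_2$, and then along the base of the resulting triangles. This replaces $(H_1,H_2)$ by $(H_1+H_2,\,H_1H_2/(H_1+H_2))$, which ensures $H_1\geq2H_i$. Finally, compress along all the axes to obtain a staircase.
\end{proof}

We can now prove maximal rank when there is a small margin in the volume.

\begin{Proposition}\label{margin}
For every alcoved $\Pi$ and every $\delta>0$ there is $\epsilon>0$ with the following property. Let $A$ be an $\epsilon$-model of a polytope $P$ of type $\Pi$, and let $r$ be a multiple of $\#\Pi$. Suppose that $w(P)=(1+\tau)^nr$ with $\delta/m\leq|\tau|\leq\frac12$. Then $\rk_r(A)=rc_n(m)$ if $\tau>0$, and $\rk_r(A)=|A|$ if $\tau<0$.
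\end{Proposition}

\begin{proof}
By Lemma~\ref{cut} and (M2), we may assume that $P$ is a simplex. Fix $k$ large in terms of $\delta$. For small $\epsilon$ the number $r$ is large, so $r=sk^n+s'(k+1)^n$ with both summands at least $r/3$. Cut $P$ into two simplices with volumes in this ratio. We may thus assume $r=sk^n$.

By Lemmas~\ref{corner} and \ref{thin}, we may assume that $A$ lies between the sets $\Sigma(H,1\pm C/(km))$, where $H_i=(1+\tau)k(m+i-1)$ for $i\geq2$. Comparing volumes gives $H_1=(1+\tau)skm$. Put
$$A^*=\{a\in\NN^n:a_1<s\psi(a)\},\qquad\psi(a)=m\Big(k\big(1+\tfrac\tau2\big)-\sum_{i\geq2}\frac{a_i}{m+i-1}\Big).$$
Since $k\delta$ is large, $A\supseteq A^*$ if $\tau>0$ and $A\subseteq A^*$ if $\tau<0$. Cut $A^*$ into $s$ pieces along the hyperplanes $a_1=j\psi(a)$, and compress each piece along $e_1$. Its rows then have length within $1$ of $\psi_+$. So it contains the set $G_k$ of Lemma~\ref{examples} if $\tau>0$, and it is contained in $G_k$ if $\tau<0$. Now apply Lemma~\ref{cut}.
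\end{proof}

\begin{Lemma}\label{cap}
Let $\ell$ be an affine function with $\ell(P)=[0,1]$, and let $0<h_0\leq h\leq1/(4n^2)$. Assume that the cap $P''=P\cap\{\ell\leq h\}$ has type $\Pi$ and that $\rho=w(P'')$ is a multiple of $\#\Pi$. Let $\delta>0$, and let $A$ be an $\epsilon$-model of $P$, with $\epsilon$ small in terms of $\delta,h_0,\Pi$. Then one can impose $\rho$ points of multiplicity $m$ on $A$, and for the order given by $-\ell$ the residual satisfies
$$A\cap\{\ell>h+\delta/m\}\subseteq A'\subseteq A\cap\{\ell>h-\delta/m\}.$$
\end{Lemma}

\begin{proof}
We may assume that $\lambda=\delta/m$ is small. Use affine coordinates in which $P$ lies between the balls of radii $1$ and $n$. Let $u=p_1-p_0$, where $p_i\in P$ and $\ell(p_i)=i$. The affine map
$$\Phi(x)=\Big(1-\frac\lambda{2n}\Big)x+\frac\lambda{2n}\cdot2n\,\ell(x)u$$
has determinant $1+\lambda/2+O(\lambda^2)$. For $x\in P''$ the vector $2n\,\ell(x)u$ has length at most $1$, so it lies in $P$. Therefore
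$$\Phi(P'')\subseteq P\cap\{\ell\leq h+\lambda\},\qquad P\cap\{\ell\leq h-\lambda\}\subseteq\Phi^{-1}(P'').$$
Thus the final segment $A\cap\{\ell\leq h+\lambda\}$ contains an $O(\epsilon)$-model of $\Phi(P'')$, and $A\cap\{\ell\leq h-\lambda\}$ is contained in an $O(\epsilon)$-model of $\Phi^{-1}(P'')$, with constants depending on $h_0$. Apply Proposition~\ref{margin} and \eqref{segment}.
\end{proof}

\begin{Remark}\label{trim}
Let $\Pi'\subseteq\Pi$ be alcoved, and let $P'\subseteq P$ be their images under one affine map. After dilating both by a large integer, we can pass from $\Pi$ to $\Pi'$ by enforcing the facet inequalities of $\Pi'$ one unit at a time. Each step removes an alcoved cap which is as thin as Lemma~\ref{cap} requires. So there is an integer $M=M(\Pi,\Pi')$ with the following property. If $M$ divides $w(P)$, and $\epsilon$ is small in terms of $\delta,\Pi,\Pi'$, then imposing $w(P)-w(P')$ points in several steps takes any $\epsilon$-model $A$ of $P$ to a $\delta$-model of $P'$. The result is the subset of $A$ defined by the new inequalities, up to points of $A$ within $\delta/m$ of the new hyperplanes. We call this \emph{trimming}.
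\end{Remark}

A model is known only approximately near the boundary. The main result of this section produces two parallel facets along which it is known exactly.

\begin{Proposition}\label{slab}
Let $\delta>0$, let $k$ be large in terms of $\delta$, let $\Lambda\geq1$ be an integer, and let $\epsilon$ be small in terms of $\delta,k,\Lambda$. Let $m\geq k^2$ and let $q\in[km/2,2km]$ be an integer. Let $P$ be a simplex of integer weight $r$ that has an $\epsilon$-model. Then there are a multiple $r'\geq r/C$ of $\Lambda$ and a simplex $P'\subset\RR^{n-1}$, with $q\vol(P')=r'c_n(m)$, such that the following holds. By degenerating, and imposing $r-r'$ points in all, we can take every $\epsilon$-model of $P$ to a subset of $\ZZ^{n-1}\times[q]$ each of whose $q$ layers is a $\delta$-model of $P'$.
\end{Proposition}

\begin{proof}
Put $h=1/(4n^2)$. A hyperplane through a face of codimension two cuts from $P$ a simplex of any prescribed weight between $hr/2$ and $hr$. We remove such a cap by Lemma~\ref{cap}. We may therefore assume that $r$ is divisible by $\Lambda$ times any given integer depending only on $n$. This ensures all the divisibility conditions needed below.

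Let $A$ be an $\epsilon$-model of $P$. By Lemmas~\ref{corner} and \ref{thin} we may assume that $P=S(H)$, with $H_n=q/(1-h)$, with $H_i\geq m/(C\epsilon)$ for $i<n$, and with $H_1\geq2H_i$ for $i>1$, and that
$$\Sigma^-:=\Sigma(H,1-C\epsilon/m)\subseteq A\subseteq\Sigma(H,1+C/(km)).$$
So $A$ is an $O(1/k)$-model of $P$. The cap $a_n\geq q$ has weight $\rho=h^nr$. Impose $\rho$ points as in Lemma~\ref{cap}, and let $A'$ be the residual. Put $T=A\cap\{a_n\geq q\}$, $V=\vol(P)$ and $\eta=(\epsilon+k^{-2})/m$. We claim that
\begin{equation}\label{tip}
|T|\leq\rho c_n(m)+O(\eta V),\qquad\rk_\rho(T)\geq\rho c_n(m)-O(\eta V).
\end{equation}

Degenerations preserve cardinality, so $|A|=V+O(\eta V)$ by (M1). Layer $j<q$ of $\Sigma^-$ has as many points as the volume of the slice $a_n=j+\frac12$ of $P$, up to a factor $1+O(\epsilon/m)$. The midpoint rule has relative error $O(q^{-2})$, so $|A\setminus T|\geq(1-h^n)V-O(\eta V)$. This is the first inequality.

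For the second, note that $T$ contains a translate of $\Sigma(hH,1-O(\epsilon/m))$. Use Lemma~\ref{thin} to bring the sides $hH_2,\ldots,hH_n$ down to $t=m+\frac{n-1}2$. The inner estimate loses $O(\eta)$ in all; the last side contributes $O(t/q^2)$. The first side becomes $\rho t(1+O(m^{-2}))$. We reach a set containing $\Sigma((\rho t,t,\ldots,t),1-O(\eta))$. The latter consists of all but $O(\eta V)$ points of $\Sigma((\rho t,t,\ldots,t),1)$, which is the poised set $T_\rho$. This proves \eqref{tip}.

By \eqref{segment} and \eqref{tip}, the sets $A'$ and $A\setminus T$ differ in
$$O(\eta V)=O(k\epsilon+1/k)\,H_1\cdots H_{n-1}$$
points. Compress $A'$ along $e_1,\ldots,e_{n-1}$, so that every layer is a staircase. This does not decrease the number of points of $\Sigma^-$ in any layer. In the coordinates $\xi_i=a_i/H_i$, $i<n$, let
$$\Omega=\Big\{\xi_i\geq\frac h{4n},\ \sum\xi_i\leq\frac{3h}4\Big\},\qquad P'=\Big\{\xi_i\geq\frac h{2n},\ \sum\xi_i\leq\frac h2\Big\}.$$
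If a layer $j\geq q$ met $\Omega$, it would have at least $H_1\cdots H_{n-1}/C$ points. If a layer $j<q$ missed a lattice point of $\Omega$, it would miss that many points of $\Sigma^-$. Both are impossible when $k\epsilon+1/k$ is small. So over $\Omega$ our set is exactly $(\Omega\cap\ZZ^{n-1})\times[q]$.

Our set is also a model of $P\cap\{a_n\leq q\}$, with a precision that tends to $0$ as $k$ grows. Trim it to $P'\times[0,q]$ by Remark~\ref{trim}. The new inequalities do not involve $a_n$, and $P'$ lies in the interior of $\Omega$, so the result has the required form.
\end{proof}

\section{Models of simplices are poised}

The goal of this section is to remove the margin from Proposition~\ref{margin}.

\begin{Theorem}\label{poised}
For every $n\geq2$ there is $\epsilon_n>0$ with the following property. For every $r$, and every $m$ large in terms of $n$ and $r$, each $\epsilon_n$-model of a simplex in $\RR^n$ that has exactly $rc_n(m)$ elements is $m$-poised.
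\end{Theorem}

\begin{Remark}\label{products}
By (M1), after rescaling by $1+O(\epsilon_n/m)$ we may assume that the simplex has weight $r$. If the theorem holds in dimension $n$, then after decreasing $\epsilon_n$ it also holds for products of simplices, and in particular for boxes, provided that $n!$ divides $r$. Indeed, cut successively along the walls of the alcoves. By (M1), each wall can be moved by $O(\epsilon_n/m)$ so that the points are divided exactly in proportion to the volumes. Then use (M2) and Lemma~\ref{cut}.
\end{Remark}

We start with the plane.

\begin{Proposition}\label{plane}
Theorem~\ref{poised} holds for $n=2$.
\end{Proposition}

\begin{proof}
Apply Proposition~\ref{slab} with $\delta=1/100$, $q=k(2m+1)$ for a large $k$, and $\Lambda=4k$. After compressing we have a staircase with row lengths $f(0)\geq\cdots\geq f(q-1)$. Here $|f-L|\leq3\delta L/m$ for some $L\geq m/\delta$, and $\sum f$ is a multiple of $4kc_2(m)=qm+km$.

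For a nonincreasing $f:[q]\to\ZZ$, let $g$ be the decreasing rearrangement of $f(j)-|\lfloor j/k\rfloor-m|$, and let $\Psi f$ be the decreasing rearrangement of $g(j)+\lfloor j/2k\rfloor$. The map $\Psi$ preserves pointwise inequalities and commutes with adding constants. We write sequences in blocks of $k$ equal entries, with exponents counting blocks. For $\chi=(1^m,0^{m+1})$ and $\chi'=(1^{2m},0)$, direct computation gives
$$\Psi\chi=0,\quad\Psi(2\chi)=\Psi\chi'=\chi,\quad\Psi(2\chi')=(2^m,1^m,0)\geq2\chi,\quad\Psi1=(1^{m+1},0^m)\leq\chi'.$$

Suppose $f\geq m+\chi$, so that $\Psi f\geq m$. Cut a transposed copy of $T_k$ from each of the two left corners of the staircase, and compress. The rows now have lengths $g$. Cut a transposed copy of $T_{2k}$ from the lower left corner, and compress again. The rows now have lengths $\Psi f-m$. So we may replace $f$ by $\Psi f-m$. This \emph{round} removes $4kc_2(m)$ elements and lowers $\min f$ by at most $m+1$.

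If $w=\max f-\min f\geq2$, then at most three rounds decrease $w$. To see this, normalize so that $0\leq f\leq w$.
\begin{itemize}
\item If $0<f(km)<w$, then $\chi\leq f\leq w-1+\chi$, so $0\leq\Psi f\leq w-1$.
\item If $f(km)=0$, then $\chi'-1\leq f\leq w-2+2\chi$, so $-1\leq\Psi^2f\leq w-2$.
\item If $f(km)=w>f(2km)$, then $2\chi\leq f\leq w-1+\chi'$, so $0\leq\Psi^2f\leq w-1$.
\item If $f(2km)=w$, then $2\chi'\leq f\leq w$, so $0\leq\Psi^3f\leq w-1$.
\end{itemize}
Initially $w\leq6\delta L/m$, so we reach $w\leq1$ while $f\geq L/2$ still holds. The condition $w\leq1$ is preserved by $\Psi$, since a nonincreasing sequence of ones and zeros is comparable with $\chi$. Finally, if $w\leq1$ and $\sum f$ is a positive multiple of $qm+km$, then $f\geq m+\chi$. So the rounds continue until the set is empty.
\end{proof}

The induction will create errors of size $\sqrt m$ along one facet. We smooth them out with the help of the following lemma. For a partition of $[0,\nu]$ by integers $0=p_0<\cdots<p_J=\nu$, put $p_{-1}=0$ and $p_{J+1}=\nu$. Let $D_p$ be the function on $[0,\nu]$ which is linear between the $p_i$ and has $D_p(p_i)=p_{i+1}-2p_i+p_{i-1}$.

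\begin{Lemma}\label{partition}
Let $K\geq1$, and let $E:[0,\nu]\to[-K,K]$ be nonincreasing with integral $0$. There is a partition with $D_p\geq E-\Gamma$ and a partition with $D_p\leq E+\Gamma$, where $\Gamma=C(1+K^{3/2}\nu^{-1/2})$ and $C$ is an absolute constant.
\end{Lemma}

\begin{proof}
The second assertion follows from the first by reflecting the interval and changing signs. Put $\Gamma_0=C_0K^{3/2}\nu^{-1/2}$ with $C_0$ large. If $\Gamma_0>K$, take $p_i=i$. Otherwise $K\leq\nu$, and $F=\lfloor E-\Gamma_0\rfloor$ satisfies $|F|\leq3K$. Starting from $l_{-1}=0$, define
$$l_i=\max\{1,\ l_{i-1}+F(p_{i-1})\},\qquad p_{i+1}=p_i+l_i,$$
until $p_j<\nu\leq p_{j+1}$.

Suppose that $l_i=l_{i-1}+F(p_{i-1})$ for all $i\leq j$. Then
$$l_i^2=\sum_{e=0}^i(l_e+l_{e-1})F(p_{e-1})\leq6K(\nu+l_i),$$
so every $l_i$ is $O(\sqrt{K\nu})$. Since $F$ is monotone, comparing the sum with an integral gives
$$0<l_j^2\leq2\int_0^\nu F+O(K\sqrt{K\nu})\leq-2\nu\Gamma_0+O(K\sqrt{K\nu}),$$
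which is absurd for large $C_0$.

Hence $l_{i-1}+F(p_{i-1})\leq0$ for some $i\leq j$. From $p_{i-1}$ on we have $F\leq0$, so $l_i=\cdots=l_j=1$ and $p_{j+1}=\nu$. This partition has $D_p(p_e)\geq F(p_{e-1})-1$ for all $e$. By monotonicity, $D_p\geq F-1$ everywhere.
\end{proof}

\begin{Proposition}\label{rough}
Assume Theorem~\ref{poised} in dimension $n$. There is a constant $K_n$ such that the following holds for every $M$ and all $m$ large in terms of $n$ and $M$. Let $B\subset\ZZ^{n-2}$ be a box and $q$ an even integer, and suppose that $q$, the real number $L$ and the sides of $B$ all lie in $[K_nm,Mm]$. Let $f:B\times[q]\to\NN$ satisfy
$$|f(y,z)-L|\leq M\sqrt m,\qquad\Big|\frac1q\sum_{z\in[q]}f(y,z)-L\Big|\leq2 .$$
If the cardinality of $A=\{(x,y,z):0\leq x<f(y,z)\}$ is a multiple of $n!\,c_n(m)$, then $A$ is $m$-poised.
\end{Proposition}

\begin{proof}
Put $\nu=q/2$. Choose $\sigma$ with $L/20\leq\sigma q\leq L/10$ such that $s=\frac12\sigma q^2|B|$ is a multiple of $n!\,c_n(m)$. Let $Z_1=Z_2$ consist of the first $s$ points of $\NN\times B\times[q]$ in the order given by $x+\sigma z$. Define $Z_3=Z_4$ in the same way from $x+4\sigma z$. The row lengths of these \emph{wedges} are nonincreasing in $z$, and are respectively
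$$\sigma(q-z)+O(1+\sigma),\qquad4\sigma(\nu-z)_++O(1+\sigma),$$
with absolute constants. The wedges are $O(1/K_n)$-models of products of a triangle and a box, so they are $m$-poised by Remark~\ref{products}.

We use the same letters for the variables and their exponents. At a general point $(x_i,z_i)$, for $i=1,\ldots,4$, consider the conditions that the coefficients of $(x-x_i)^ey^b(z-z_i)^j$ vanish for all $(e,b,j)\in Z_i$. They can be studied one plane slice at a time, and in each slice they define a monomial ideal. By compression we may assume that $f$ is nonincreasing in $z$. Fix a slice, let $\bar f$ be its mean row length, and suppose $|f-\bar f|\leq K$ on it, with $K\geq1$. Put
$$L'=\bar f-2\sigma q,\qquad\Gamma=C(1+\sigma)+C_MK^{3/2}m^{-1/2},$$
where $C$ is a large absolute constant and $C_M$ is large in terms of $M$.

\emph{Claim.} Let $0\leq c\leq\min f$ be an integer. On the part $x\geq c$ of the slice, the map given by these conditions is surjective if $c\leq L'-\Gamma$ and injective if $c\geq L'+\Gamma$.

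Divide by $x^c$ and fix an integer $d\geq\max f$. Our space is then the subspace of $H^0(\PP^1\times\PP^1,\mathcal O(d-1,q-1))$ defined by a monomial ideal at $(\infty,\infty)$, whose staircase has row lengths $\lambda_0(j)=d+c-f(q-1-j)$. Automorphisms of the two factors preserve monomial ideals. So we may instead consider five monomial ideals at finite points $(x_i,z_i)$, with row lengths $\lambda_0,\ldots,\lambda_4$, as conditions on all polynomials $F=\sum_{j<q}F_j(x)z^j$ with $\deg F_j<d$. It suffices to find one position of the points at which the rank is as claimed.

Take distinct $x_i$, and put $z_i=\tau^{t_i}$ and $F_j=\tau^{U(j)}G_j$, for real numbers $t_i$ and $U(j)$. Let $\pi_i(j)\in[q]$ be the position of $j$ when $[q]$ is ordered by $U(j)+t_ij$; we perturb $U$ to avoid ties. At the $i$-th point, the conditions of order $e$ in $x$ are
$$\sum_jj^{\,l}\,\tau^{U(j)+t_ij}\,G_j^{(e)}(x_i)=0\qquad\text{for all $l\in[q]$ with }\lambda_i(l)>e.$$
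All maximal minors of this Vandermonde system are nonzero. So, as $\tau\to0$, the span of these conditions tends to the span of the conditions $G_j^{(e)}(x_i)=0$ with $\lambda_i(\pi_i(j))>e$. The limit is a Hermite interpolation problem for each $G_j$ separately, with $\sum_i\lambda_i(\pi_i(j))$ conditions. Our map is therefore surjective if this sum is at most $d$ for all $j$, and injective if it is at least $d$ for all $j$.

Write $j=\nu-\frac12\pm(a+\frac12)$ with $a\in[\nu]$. Given a partition $p$ of $[0,\nu]$, let $\psi$ be linear between the $p_i$, with $\psi(0)=0$ and $\psi(p_{i+1})=\psi(p_i)+2p_i+1$. Then $\varphi(a)=\psi(a)+2a+1$ satisfies $\varphi(p_i)=\psi(p_{i+1})$. We choose
$$U(j)=\psi(a)+a+\tfrac12,\qquad t_0=0,\quad t_1=-t_2=1,\quad t_3=-t_4\gg0.$$
Then $\pi_0(j)\in\{2a,2a+1\}$ and $\{\pi_3(j),\pi_4(j)\}=\{\nu-1-a,\nu+a\}$. The order $\pi_1$ compares the values of $\varphi$ on the upper half of $[q]$ with the values of $\psi$ on the lower half, and $\pi_2$ does the opposite. If $a=(1-\theta)p_i+\theta p_{i+1}$, then up to $O(1)$ the numbers $\pi_1(j)$ and $\pi_2(j)$ are, in some order,
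$$a+(1-\theta)p_{i+1}+\theta p_{i+2}\qquad\text{and}\qquad a+(1-\theta)p_{i-1}+\theta p_i .$$
Their sum is $4a+D_p(a)$. Consequently
$$d-\sum_{i=0}^4\lambda_i(\pi_i(j))=L'-c+\sigma D_p(a)-\big(\bar f-f(q-1-\pi_0(j))\big)+O(1+\sigma).$$
The term in parentheses lies between $\bar f-f(q-2-2a)$ and $\bar f-f(q-1-2a)$. Both are nonincreasing step functions of $a$ with mean $O(K/q)$. Subtract the mean, divide by $\sigma$, and apply Lemma~\ref{partition} to each. Since $1/(20M)\leq\sigma\leq M$, this proves the claim.

By Lemma~\ref{cut}, applied at the four points, it now suffices to show that the common kernel of the conditions is poised. Pass to its initial exponents for the order given by $x$. By the claim, and as in \eqref{segment}, each slice now lies between the rectangles of lengths $L'\pm(\Gamma+1)$. Compress along the rows.

We started with $K=O(\sqrt m)$ and have reached $K=O(m^{1/4})$, with constants depending on $M$. Repeat the construction with the same wedges. This time $K^{3/2}m^{-1/2}$ tends to $0$, so all rows end with length $L-4\sigma q+O(1+\sigma)$, where the constant is absolute. This is an $O(1/K_n)$-model of a box, and Remark~\ref{products} applies.
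\end{proof}

We now carry out the induction.

\begin{proof}[Proof of Theorem~\ref{poised}]
Let $N\geq3$ and assume the theorem in dimensions $2,\ldots,N-1$. Let $\Lambda$ be a common multiple of $(N-1)!$ and of the integer that Remark~\ref{trim} attaches to the standard simplex inside the unit cube of $\RR^{N-1}$. Choose multiples of $10$
$$\kappa,\quad k_3',\ldots,k'_{N-1},\quad k_2,\ldots,k_{N-1},\quad k$$
in this order, each large in terms of its predecessors and divisible by their product. We shall apply Proposition~\ref{slab} with these constants in the reverse order, so each application provides the precision required by the next. Choose $\epsilon_N$ last. By (M1), $r$ is then as large as we like in terms of all these constants. From now on $r$ is fixed and $m\to\infty$. Implied constants in estimates involving $m$ may depend on everything except $m$.

We use coordinates $(x,y,z)$ with $y=(y_2,\ldots,y_{N-1})$. \emph{Rows} are parallel to the $x$-axis, and \emph{layers} are the slices on which $z$ is constant. Put
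$$b=c_{N-1}(m+1),\qquad q=km,\qquad h=\kappa(m+N-1),$$
$$B=\prod_{i=2}^{N-1}[k_i(m+i)],\qquad B'=[q_2]\times\prod_{i=3}^{N-1}[k_i'(m+i)],\qquad q_2=2\kappa(m+4-N)+1,$$
and $Q=|B|$, $Q'=|B'|$. By Lemmas~\ref{cut} and \ref{examples}(a), the following sets are $m$-poised:
\begin{equation}\label{towers}
\Delta_2(m)\times B,\qquad\Delta_{N-1}(m)\times[h],\qquad\Delta_n(m+1)\times\prod_{i=n+1}^{N-1}[k_i(m+i)]\times[q].
\end{equation}
Here $2\leq n\leq N-1$, and $k_i$ may be replaced by $k'_i$. Every use of Lemma~\ref{slices} below relies on one of these sets.

Let $\iota:B\to[Q]$ be the lexicographic numbering with leading digit $y_2$. It is a linear function. To a \emph{profile} $\pi:[q]\to\NN$ we attach the set
$$A_B(\pi)=\{(x,y,z)\in\NN\times B\times[q]:Qx+\iota(y)<\pi(z)\},$$
whose layer $z$ has $\pi(z)$ points. We define $A_{B'}(\pi)$ in the same way. The \emph{weight} of $\pi$ is its mean divided by $b$. We use two operations, which are valid for both $B$ and $B'$.

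\emph{Straightening.} Suppose that the rows of $A\subset\NN\times B\times[q]$ are compressed, and that within each layer their lengths differ by at most $\omega\geq1$. Let $\pi$ list the sizes of the layers. Let $\rho$ be a multiple of $(N-1)!$ with $C\omega mQ\leq\rho b\leq\min\pi$, where $C$ is large in terms of $N$. In the order given by $Qx+\iota(y)$, the last $\rho b$ points of each layer form an $\epsilon_{N-1}$-model of a box, so they are $(m+1)$-poised. By Lemma~\ref{slices} we may replace $A$ with $A_B(\pi-\rho b)$. Fix a multiple $\rho_0$ of $\Lambda$, depending only on the constants chosen before $\epsilon_N$, that is large enough for $\omega=1$.

\emph{Splitting.} Suppose that $\pi=\pi_1+\pi_2+\rho_0b$ with $\pi_1(z)=\lceil\alpha+\gamma z\rceil$. A hyperplane cuts $A_B(\pi_1)$ from $A_B(\pi)$, and the rest can be compressed and straightened to $A_B(\pi_2)$. So it suffices to treat $\pi_1$ and $\pi_2$. After an arbitrarily small change of $\gamma$, we can choose $\alpha$ to give $\pi_1$ a prescribed integer weight.

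\smallskip
\emph{Step 1: a monotone profile.} Start from an $\epsilon_N$-model of a simplex of weight $r$, with $rc_N(m)$ elements. Apply Proposition~\ref{slab} with height $q$. Then apply it to the slices of dimension $n=N-1,\ldots,2$ in turn, with multiplicity $m+1$ and height $k_n(m+n)$. We have
$$c_N(m)=\frac mN\,b,\qquad c_n(m+1)=\frac{m+n}n\,c_{n-1}(m+1).$$
So the new simplex has weight $r'/(Nk)$ the first time and $r'/(nk_n)$ afterwards, and we can make these weights integers. In the last application we make $r'$ a multiple of $\Lambda$.

We obtain a subset of $\ZZ\times B\times[q]$ whose rows are $\delta$-models of one segment, with $\delta$ small in terms of $N$. Compress the rows, straighten using about half of the points, and compress in the direction of $z$. We reach $A_B(\pi)$, where $\pi$ is nonincreasing with oscillation $O(Q)$, and its weight is a large multiple of $\Lambda$.

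\smallskip
\emph{Step 2: an almost linear profile.} Split $\pi$ with $\gamma=Q/\sqrt m$ into two profiles whose weights are large multiples of $\Lambda$, and let $\pi$ now denote either of them. Then
$$\pi(z)/Q=\pm z/\sqrt m+e(z)+O(1/Q),$$
where $e$ is monotone with bounded oscillation. Divide $[q]$ into $O(\sqrt m)$ blocks of $\lfloor\sqrt m\rfloor$ consecutive integers and one shorter block. Let $\omega_j$ be the oscillation of $e$ on block $j$. On a full block the numbers $\pi(z)/Q$ lie within $\omega_j+O(m^{-1/2})$ of equally spaced points of $\RR/\ZZ$. Since $\sum\omega_j=O(1)$, we get, uniformly for $i\in[Q]$,
$$\#\{z:\ \pi(z)\bmod Q>i\}=q(1-i/Q)+O(\sqrt m).$$
The row over $(y,z)$ has length $\lfloor\pi(z)/Q\rfloor$, plus $1$ if $\pi(z)\bmod Q>\iota(y)$. Hence the size of the plane slice over $y$ is $-q\iota(y)/Q+O(\sqrt m)$ plus a number independent of $y$.

In these planes we impose $\rho$ points of multiplicity $m$, with the order given by $qx+z$. We take for $\rho$ a multiple of $2k\Lambda$ that uses about half of each plane. The last $\rho c_2(m)$ points of each plane are $m$-poised, by compression and Proposition~\ref{rough} for $n=2$. The residual is therefore
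$$\{(x,y,z)\in\NN\times B\times[q]:qx+z<t(y)\},\qquad t(y)=t_0-q\iota(y)/Q+O(\sqrt m).$$
Its row lengths differ by at most $3$. The identity $\sum_{i\in[Q]}\lceil\xi-i/Q\rceil=\lceil Q\xi\rceil$ shows that its layer $z$ has size
\begin{equation}\label{linear}
\sum_{y\in B}\Big\lceil\frac{t(y)-z}q\Big\rceil=\frac{Q(t_0-z)}q+O(Q/\sqrt m).
\end{equation}
The weight has dropped by $\rho(N-1)!\,k_2\cdots k_{N-1}/(2k)$, so it is still a large multiple of $\Lambda$.

\smallskip
\emph{Step 3: confining the error to one hyperplane.} The layers are now $C/k_2$-models of one box, where $C$ depends only on $N$, and the weight of this box is a multiple of $\Lambda$. Trim them to a simplex, using points of multiplicity $m+1$. Then repeat Step~1 for $n=N-1,\ldots,2$ with $B'$ in place of $B$, omitting the final compression in $z$. The special height $q_2$ occurs only in the last application, so \eqref{towers} suffices. All layers lose the same number of points. By \eqref{linear}, we reach $A_{B'}(\pi)$ with
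$$\pi(z)=\rho b-Q\big(z/q-\tfrac12\big)+O(Q/\sqrt m),$$
where $\rho$ is a large multiple of $\Lambda$.

Put $K=k'_3\cdots k'_{N-1}$, which is $1$ if $N=3$. Put $J=5k_2\cdots k_{N-1}/(\kappa K)$ and $\rho_1=2\kappa^2K(N-1)!$. Then $Q/J=\frac1{10}Q'(1+O(1/m))$, and the choice of $q_2$ gives
$$\frac{\rho_1b}{Q'}=\frac{2\kappa^2(m+1)(m+2)}{q_2}=h-\frac12+O(1/m).$$
Split $J$ times. The first piece has a constant profile of weight $\rho-J(\rho_0+\rho_1)$, and straightening reduces it to the empty set. Each of the other $J$ pieces has weight $\rho_1$ and slope $-Q/(Jq)$, and the last one also carries the error term. It remains to treat a profile of weight $\rho_1$ of the form
$$\pi(z)=(h-1)Q'+u(z),\qquad u(z)=Q'\Big(\frac12-\frac1{10}\Big(\frac zq-\frac12\Big)\Big)+O(Q'/\sqrt m).$$
The mean $\bar u$ of $u$ is an integer. Since $0<u<Q'$, the slices $x=0,\ldots,h-2$ of $A_{B'}(\pi)$ are equal to $B'\times[q]$, and the only other slice is $\{\iota(y)<u(z)\}$, at $x=h-1$.

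\smallskip
\emph{Step 4: making the layers equal.} In these $h$ slices we impose $\rho_2=\frac12k\kappa K(N-1)!$ points of multiplicity $m$, with the order given by $q\iota(y)+z$. We have $\rho_2c_{N-1}(m)=qv$, where
$$v=\tfrac12\kappa K(m+1)\cdots(m+N-2)=\frac{\rho_1b}{4h}=\frac{Q'}4\big(1+O(1/m)\big).$$
The last $qv$ points of a full slice are those with $\iota(y)\geq Q'-v$. They form an $\epsilon_{N-1}$-model of a box, so they are $m$-poised. The last $qv$ points of the top slice form the set
$$F=\{(y,z):\bar u-v\leq\iota(y)<u(z)\}.$$

To see that $F$ is $m$-poised, compress it in the direction of $y_2$. Its lines in this direction have lengths
$$\frac{q_2}5+\frac{q_2}{10}\Big(1-\frac zq\Big)+O(\sqrt m),$$
and for fixed $z$ these lengths differ by at most $1$. Define $\sigma$ by $\frac12\sigma q^2Q'/q_2=qv/5$, so that $\sigma q=q_2/10+O(1)$. Cut off the first $qv/5$ points in the order given by $y_2+\sigma z$. They form a wedge as in the proof of Proposition~\ref{rough}, which is poised because $(N-1)!$ divides $\rho_2/5$. After compression, the remaining lines have lengths $q_2/5+O(\sqrt m)$, and for fixed $z$ these differ by at most $2$. So the rest of $F$ is poised by Proposition~\ref{rough} in dimension $N-1$.

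By Lemma~\ref{slices}, we are left with the set
$$\Big(\{x<h-1,\ \iota(y)<Q'-v\}\cup\{x=h-1,\ \iota(y)<\bar u-v\}\Big)\times[q].$$
All its layers are equal. Each is an $\epsilon_{N-1}$-model of a box with $\rho_1b-hv=\frac34\rho_1b$ points, and $(N-1)!$ divides $\frac34\rho_1$. So the layers are $(m+1)$-poised, and a last application of Lemma~\ref{slices} reduces the set to the empty set.
\end{proof}

\section{General points on projective varieties}

For bounded multiplicities we use the theorem of Alexander and Hirschowitz \cite{AH2}: \emph{if $\LL$ is an ample line bundle on a complex projective variety $Y$ and $m$ is fixed, then there is $d_0$ such that, for all $d\geq d_0$, any number of general points of multiplicity at most $m$ impose conditions of maximal rank on $H^0(Y,\LL^d)$.} Combining it with Theorem~\ref{poised} gives our main result.

\begin{Theorem}\label{main}
Let $Y$ be a smooth complex projective variety of dimension $N\geq2$ and let $\LL$ be an ample line bundle on $Y$. There is an integer $r_0$ such that for all $r\geq r_0$, $m\geq1$ and $d\geq0$, and for general points $p_1,\ldots,p_r\in Y$, the map
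$$H^0(Y,\LL^d)\longrightarrow\bigoplus_{i=1}^r\LL^d\otimes\mathcal O_{Y,p_i}/\mathfrak m_{p_i}^m$$
has maximal rank. In particular, Conjecture~\ref{conj} holds.
\end{Theorem}

\begin{proof}
It suffices to find $r_1$ and $m_1$ such that the assertion holds whenever $r\geq r_1$ and $m\geq m_1$. Indeed, for $m<m_1$ the theorem just quoted leaves only finitely many $d$, and for these the map is injective once $r\geq h^0(Y,\LL^d)$. Below, implied constants depend only on $(Y,\LL)$.

We first pass to monomials by means of a complete intersection flag, as in \cite{O3}. Let $\LL^p$ be very ample, and let $s_2,\ldots,s_N$ be general sections of it. They cut out a flag of smooth irreducible subvarieties ending in a curve $\Gamma$. Let $e=\deg\LL|_\Gamma$. Near a point of $\Gamma$, trivialize $\LL$ and take local coordinates with $x_i=s_i$ for $i\geq2$. Let $A_d$ be the set of least exponents of the sections of $\LL^d$, for the lexicographic order that compares $a_N$ first and $a_1$ last. On finitely many power series these least exponents are selected by a positive linear form \cite[Lemma~1.1]{LU}. So $H^0(Y,\LL^d)$ degenerates to $A_d$.

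Put $\ell(a)=a_1/e+p(a_2+\cdots+a_N)$ and $j=d-p(a_2+\cdots+a_N)$. If $a\in A_d$, then successively dividing by the $s_i^{a_i}$ and restricting gives a nonzero section of $\LL^j|_\Gamma$ with a zero of order $a_1$. Hence $\ell(a)\leq d$. Conversely, for large $j$ the map $H^0(Y,\LL^j)\to H^0(\Gamma,\LL^j|_\Gamma)$ is surjective, and by Riemann--Roch every order $a_1\leq je-2g(\Gamma)$ occurs. So there is a constant $K$ such that, for all $d$,
$$\{a\in\NN^N:\ell(a)\leq d-K\}\subseteq A_d\subseteq\{a\in\NN^N:\ell(a)\leq d\}.$$
Delete from $A_d$ its last points in the order given by $\ell$, or add the first missing points of $\NN^N$, to obtain a set $A$ with $rc_N(m)$ elements. It suffices to prove that $A$ is $m$-poised. Note that $A$ agrees with the set of lattice points of a simplex $\{a\geq0:\ell(a)\leq d^*\}$, except within Euclidean distance $O(1)$ of the boundary.

Next we cut $A$ into pieces that involve a bounded number of points, using the bisection scheme of Maubach \cite{Ma}. Given a simplex $(v_0,\ldots,v_N)$, cut it through the midpoint $z_N$ of $v_0v_N$ and the other $N-1$ vertices. Each half retains $N$ consecutive vertices $v_i$. Cut it in the same way at the midpoint $z_{N-1}$ of the first and last of these, and continue. After $N$ rounds we have $2^N$ simplices $(z_0,\ldots,z_N)$, where $z_0$ is the remaining $v_i$. Up to order and sign, the vectors $z_j-z_{j-1}$ are the vectors $\frac12(v_i-v_{i-1})$.

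We iterate this procedure with one change. If a piece has $\rho c_N(m)$ points, we move the midpoint along its edge, and break ties, so that the halves have $\lfloor\rho/2\rfloor c_N(m)$ and $\lceil\rho/2\rceil c_N(m)$ points. As long as the shapes stay in a fixed compact set of nondegenerate simplices, such a piece has diameter comparable to $\rho^{1/N}m$, and the relative displacement is $O(\rho^{-1/N})$. So $N$ rounds multiply the matrix of edge vectors by $\frac12(G+O(\rho^{-1/N}))$, where $G$ is a signed permutation matrix. We stop when $r_1\leq\rho\leq2^Nr_1$. The errors form a geometric series with sum $O(r_1^{-1/N})$, so for large $r_1$ the shapes do stay in a fixed compact set.

Each final piece is an $O(r_1^{-1/N})$-model of a simplex. Fix $r_1$ so large that it is an $\epsilon_N$-model. Only finitely many values of $\rho$ occur, so Theorem~\ref{poised} provides $m_1$, independent of $r$, such that all pieces are $m$-poised for $m\geq m_1$. By Lemma~\ref{cut}, so is $A$.

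Finally, take $Y=\PP^N$ and intersect the countably many open sets obtained for the various $d$ and $m$. This gives Conjecture~\ref{conj}, the case $N=1$ being Hermite interpolation.
\end{proof}

We can now answer the second part of Question~\ref{question}. Let $r_0(N)$ be the threshold for $(\PP^N,\mathcal O(1))$.

\begin{Corollary}\label{alpha}
Let $X$ be a set of $r\geq r_0(N)$ very general points of $\PP^N$. Then for every $m\geq1$
\begin{align*}
\alpha_m(X)&=\min\left\{d:\binom{d+N}N>r\binom{m+N-1}N\right\},\\
\operatorname{reg}I_X^{(m)}&=1+\min\left\{d:\binom{d+N}N\geq r\binom{m+N-1}N\right\}.
\end{align*}
\end{Corollary}

\begin{proof}
Both formulas follow from \eqref{HF}. For the second, $R/I_X^{(m)}$ is Cohen--Macaulay of dimension one, so its regularity is the first degree in which its Hilbert function equals its multiplicity.
\end{proof}

By apolarity we also obtain Iarrobino's prediction \cite{Ia} for powers of sufficiently many linear forms.

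\begin{Corollary}\label{powers}
Let $r\geq r_0(N)$ and $e\geq1$, and let $l_1,\ldots,l_r\in R$ be general linear forms. Then for all $d\geq e$
$$\dim\big(R/(l_1^e,\ldots,l_r^e)\big)_d=\max\left\{0,\ \binom{d+N}N-r\binom{d-e+N}N\right\}.$$
\end{Corollary}

\begin{proof}
By the duality of Emsalem and Iarrobino \cite{EI}, the left side equals $\dim(I_X^{(d-e+1)})_d$, where $X$ is the set of points dual to the $l_i$. The quotient is Artinian, so only finitely many $d$ need to be considered. Apply Theorem~\ref{main}.
\end{proof}

Some lower bound on $r$ is necessary. For example, the powers of the conic through five points of $\PP^2$, and of the quadric through nine points of $\PP^3$, violate \eqref{HF}. For Seshadri constants on $\PP^N$ the bound $r\geq3^N$ is known to suffice \cite{It}. This suggests the following question.

\begin{Question}
Does \eqref{HF} hold for all $m$ and $d$ as soon as $r\geq3^N$?
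\end{Question}

\end{document}
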